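# Differentiability of the lower-tail rate function in first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider first-passage percolation on $\mathbb Z^d$, $d\ge2$, with i.i.d. weights whose atom at zero is subcritical. The probability that a passage time falls short of its typical value by a linear amount is known to decay exponentially, with a convex rate function. On a tree, this function has a corner at the typical value. Whether such a corner can occur on a lattice is a form of the question of the upper critical dimension. In this paper, we prove that the rate function is continuously differentiable in every dimension, without any moment assumption. In particular, its slope at the time constant is zero. To this end, we combine a stopping inequality for directed pieces of paths with a large number of independent attempts at a rare local event. The same method gives an explicit rate along the coordinate axes.

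## 1 Introduction

This work deals with first-passage percolation on $\mathbb Z^d$. The edges carry i.i.d. non-negative weights, and the passage time $T(x,y)$ is the smallest total weight of a path from $x$ to $y$. The model describes random growth, and it is the undirected, zero-temperature counterpart of the polymer in a random environment. We refer to [3] for a survey.

The ratio $T(0,nx)/n$ converges to a time constant $\mu(x)$. Grimmett and Kesten [8] and Kesten [13] showed that, for $t<\mu(x)$, the probability of $\{T(0,nx)\le nt\}$ decays exponentially in $n$. Its rate $J(x,t)$ is a convex function. General directions, and large deviations of the whole metric, are treated by Verges [21].

Our aim is to study the regularity of $J$, and above all its behaviour at distance $\varepsilon$ below the time constant. Two different pictures are available. In solvable planar directed models, the analogous function is of order $\varepsilon^{3/2}$ [19, 10]. On a regular tree it is of order $\varepsilon$, which reflects the frozen phase of Derrida and Spohn [7]. On $\mathbb Z^d$, scaling arguments predict the order $\varepsilon^{1/(1-\chi)}$, where $\chi$ is the fluctuation exponent [17]. Lam and Nakajima [14] obtain this exponent under unproved hypotheses. Physicists disagree on whether $\chi$ vanishes above some finite dimension, in which case the picture of the tree could take over (compare [15] and [16]).

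Rigorously, Talagrand's inequality [20] gives a lower bound of order $\varepsilon^2$ under an exponential moment, and convexity gives an upper bound of order $\varepsilon$. To our knowledge, no better upper bound was known for $d\ge3$, and the differentiability of $J$ was open in every dimension. We prove that $J$ is continuously differentiable on the interior of its domain. Hence the linear behaviour seen on trees occurs in no finite dimension. Along the axes we obtain the bound $\varepsilon(\log1/\varepsilon)^{-c}$. We do not obtain the predicted power of $\varepsilon$.

The first step of the method is to view a corner of $J$ as a segment in the boundary of a convex set of exponential tilts. We then attempt a rare favourable event at many points of the lattice, so that the number of available hyperplanes appears as a gain. This idea is borrowed from Junk's proof that the critical moment exponent of a directed polymer in weak disorder is at least $1+2/d$ [11] (see also [12]). The other ingredients are classical: a submultiplicative sum over hyperplanes, as used by Alexander [2], the bridges of Hammersley and Welsh [9], and a tree-graph inequality in the manner of Aizenman and Newman [1].

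Section 2 introduces the model and the tools. The results are stated in Section 3, and Section 4 outlines the argument. Section 5 contains the estimates on bridges. The two theorems are proved in Sections 6 and 7.

## 2 First-passage percolation and preliminary results

We first recall the basic facts on the model, then express the rate function as a support function, and finally state an inequality for disjoint paths.

### 2.1 The model

Let $d\ge2$, and let $(\tau_e)$ be i.i.d. weights with values in $[0,\infty)$, distributed as $\tau$. **Throughout, we assume that $\mathbb P(\tau=0)<p_c$,** where $p_c$ is the threshold of bond percolation on $\mathbb Z^d$. We write $a$ for the minimum of the support of $\tau$, $|x|$ for the $\ell^1$ norm, and $T(\pi)$ for the total weight of a path $\pi$. The positive constants $c,C$ may change from line to line.

We use two results of Kesten [13]. First, for $x\in\mathbb Z^d$, $T(0,nx)/n$ converges in probability to a constant $\mu(x)$. Second (Proposition 5.8 there),

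$$
\mathbb P\big(\text{some self-avoiding path from }0\text{ has at least }n\text{ edges and }T(\pi)<cn\big)\le Ce^{-cn}. \tag{2.1}
$$

By (2.1), every non-empty family of self-avoiding paths from a given vertex almost surely has a fastest element. Ties are broken according to a fixed order.

Harris' inequality states that decreasing non-negative functions of the weights are positively correlated. It shows that $y\mapsto-\log\mathbb Ee^{-sT(0,y)}$ is subadditive. Hence the *Lyapunov exponent*

$$
\lambda_s(y)=\lim_{n\to\infty}-\frac1n\log\mathbb Ee^{-sT(0,ny)},\qquad s\ge0,
$$

exists, and $\mathbb Ee^{-sT(0,y)}\le e^{-\lambda_s(y)}$. It is concave and non-decreasing in $s$. For $s>0$ it extends to a norm on $\mathbb R^d$ which has the symmetries of the lattice. By (2.1),

$$
c\,(s\wedge1)|y|\le\lambda_s(y)\le-|y|\log\mathbb Ee^{-s\tau}. \tag{2.2}
$$

Note also that $-\log\mathbb Ee^{-s\tau}\le(a+\varepsilon)s+C_\varepsilon$ for each $\varepsilon>0$.

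For $\theta=(p,s)\in\mathbb R^d\times\mathbb R$ and a path $\pi$ from $x$ to $y$, put

$$
w_\theta(\pi)=e^{p\cdot(y-x)-sT(\pi)},\qquad w_\theta(x,y)=e^{p\cdot(y-x)-sT(x,y)}.
$$

We call $w_\theta(\pi)$ the *value* of $\pi$. It is multiplicative under concatenation, and $w_{\theta+\theta'}=w_\theta w_{\theta'}$. If $s\ge0$, then $w_\theta(\pi)\le w_\theta(x,y)$.

### 2.2 Some convex analysis

The central object of the paper is the closed convex set

$$
K=\{(p,s):\ s\ge0,\ p\cdot y\le\lambda_s(y)\text{ for all }y\}
=\{\theta:\ s\ge0,\ \mathbb Ew_\theta(0,y)\le1\text{ for all }y\in\mathbb Z^d\}.
$$

Its only point with $s=0$ is the origin. By (2.2), $(0,s)$ is an interior point for each $s>0$. For $\theta\in K$,

$$
\mathbb Ew_\theta(0,y)\le e^{p\cdot y-\lambda_s(y)}\le1. \tag{2.3}
$$

On the open cone $\mathcal C=\{(x,t)\in\mathbb R^d\times\mathbb R:\ t>a|x|\}$, define

$$
J(x,t)=\sup_{(p,s)\in K}(p\cdot x-st)=\sup_{s\ge0}\big(\lambda_s(x)-st\big). \tag{2.4}
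$$

This function is finite by (2.2). The next lemma is standard.

**Lemma 2.1 (Dual formula).** *For $x\in\mathbb Z^d$ and $t>a|x|$,*

$$
\lim_{n\to\infty}-\frac1n\log\mathbb P\big(T(0,nx)\le nt\big)=J(x,t).
$$

*Proof.* By Harris' inequality,

$$
\mathbb P\big(T(0,(n+m)x)\le nt+mt'\big)\ge\mathbb P\big(T(0,nx)\le nt\big)\,\mathbb P\big(T(0,mx)\le mt'\big).
$$

So the limit $I(t)$ exists, and $\mathbb P(T(0,nx)\le nt)\le e^{-nI(t)}$. The function $I$ is finite, convex and non-increasing on $(a|x|,\infty)$, and it vanishes for $t>\mu(x)$. Markov's inequality gives $I(t)\ge J(x,t)$.

Conversely, let $-s$ be a subgradient of $I$ at $t$. If $s=0$, then $I(t)=0\le J(x,t)$. If $s>0$, then for every $H>0$,

$$
\mathbb Ee^{-sT(0,nx)}=\int_0^\infty ns\,e^{-nst'}\,\mathbb P\big(T(0,nx)\le nt'\big)\,dt'\le nsH\,e^{-n(I(t)+st)}+e^{-nsH}.
$$

Taking $H$ large gives $\lambda_s(x)\ge I(t)+st$. ∎

We use the following facts from [18]. A point lying strictly between a point of $K$ and an interior point of $K$ is interior. For $(x,t)\in\mathcal C$, the set of maximisers $(p,s)$ in (2.4) is non-empty, compact and convex, and $J$ is differentiable at $(x,t)$ if and only if this set is a singleton. Finally, a differentiable convex function on an open set is continuously differentiable.

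### 2.3 An inequality for disjoint paths

Let $\Gamma_1,\dots,\Gamma_k$ be families of paths, and let $t_i:\Gamma_i\to\mathbb R$ be deterministic. The inequality of van den Berg and Kesten [5] (see [4] for general product measures) states that

$$
\mathbb P\big(\exists\text{ edge-disjoint }\pi_i\in\Gamma_i\text{ with }T(\pi_i)\le t_i(\pi_i)\ \forall i\big)\le\prod_{i=1}^k\mathbb P\big(\exists\,\pi\in\Gamma_i:\ T(\pi)\le t_i(\pi)\big). \tag{2.5}
$$

**Lemma 2.2.** *Suppose that the paths of each $\Gamma_i$ have the same endpoints, and let $\theta_i=(p_i,s_i)$ with $s_i>0$. Then*

$$
\mathbb E\sup\Big\{\prod_iw_{\theta_i}(\pi_i):\ \pi_i\in\Gamma_i\text{ edge-disjoint}\Big\}\le\prod_i\mathbb E\sup_{\pi\in\Gamma_i}w_{\theta_i}(\pi).
$$

*Proof.* Write $e^{-s_iT(\pi_i)}=\int_0^\infty s_ie^{-s_it_i}\mathbf 1_{\{T(\pi_i)\le t_i\}}\,dt_i$, move the supremum inside the integrals, and apply (2.5). ∎

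## 3 Statement of the theorems

**Theorem 3.1.** *In every dimension $d\ge2$, the rate function $J$ is continuously differentiable on $\mathcal C$. In particular, if $x\in\mathbb Z^d$ and $\mu(x)>a|x|$, then*

$$
J\big(x,\mu(x)-\varepsilon\big)=o(\varepsilon)\qquad\text{as }\varepsilon\downarrow0 .
$$

Since $T(0,nx)\ge an|x|$, the condition $\mu(x)>a|x|$ only says that lower deviations are possible. It holds for all $x\ne0$ as soon as $\mathbb P(\tau=a)<p_c$, by (2.1) applied to the weights $\tau_e-a$.

**Corollary 3.2.**

1. *If $x\in\mathbb Z^d$ and $\mu(x)>a|x|$, then $\lambda_s(x)<s\mu(x)$ for every $s>0$. That is, $\mathbb E\exp\big(s(n\mu(x)-T(0,nx))\big)$ grows exponentially in $n$, however small $s$ is.*
2. *If $\mathbb P(\tau=a)<p_c$, then for every $s>0$ the norm $\lambda_s$ is differentiable on $\mathbb R^d\setminus\{0\}$.*

For the analogous norm in subcritical Bernoulli percolation, smoothness is known from Ornstein–Zernike theory [6]. Our second theorem quantifies the first one along the axes.

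**Theorem 3.3.** *There is $c_d>0$, depending only on $d$, with the following property. If $\mu(e_1)>a$, then for some $C$ and all small $\varepsilon>0$,*

$$
J\big(e_1,\mu(e_1)-\varepsilon\big)\le C\,\varepsilon\,\big(\log(1/\varepsilon)\big)^{-c_d}.
$$

## 4 Strategy of proof

Suppose that $J(e_1,\cdot)$ has a corner at $\mu=\mu(e_1)$, and call $g(0,y)=\mu y_1-T(0,y)$ the gain at $y$. Let $s_*$ be the largest $s$ such that $\mathbb Ee^{sg(0,y)}\le1$ for all $y$. The corner means that $s_*>0$. Ignoring the fact that paths can backtrack, we then have three facts.

* If an endpoint $Y$ is chosen by exploring the weights from left to right, then $\mathbb Ee^{s_*g(0,Y)}\le1$. Otherwise, repeating the rule would produce exponential growth on polynomially many endpoints.
* For $s\le s_*$, the sum of $\mathbb Ee^{sg(0,x)}$ over a hyperplane is at least $1$, by submultiplicativity. So the first $N$ hyperplanes carry a total mass at least $N$.
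* Since $s_*$ is maximal, a gain $r$ can be made inside a small box with probability $e^{-(s_*+o(1))r}$. We call this event a *bonus*. It is rare, but almost neutral for the expectation of $e^{s_*g}$.

Now let $r$ be a large multiple of $\log N$. We attempt a bonus from the points of the first $N$ hyperplanes, and we stop at the first success. Successes are so rare that they hardly interfere. Hence this rule collects a positive power of $N$, which contradicts the first fact.

Two difficulties remain. First, paths are not directed. This is handled in Section 5, where we work with bridges. Second, a general corner of $J$ corresponds to an arbitrary segment in $\partial K$, and the mass is then carried by exponentially rare configurations. We have to show that successes are rare among these configurations too. This is the purpose of Lemma 6.4.

## 5 Estimates on bridges

Let $u\in\mathbb R^d$ satisfy $\|u\|_\infty=1$, and call $h(y)=u\cdot y$ the *height* of $y$. The *altitude* of an edge is the larger of the heights of its endpoints. If $h(x)<h(y)$, a *bridge* from $x$ to $y$ is a path from $x$ to $y$ all of whose edges have altitude in $(h(x),h(y)]$. A concatenation of bridges is a bridge.

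We write $w^+_\theta(x,y)$ for the value of a fastest bridge from $x$ to $y$, and we set it to $0$ if there is no bridge. We write $\pi_x$ for the fastest bridge from $0$ to $x$. Finally, $\mathcal F_t$ is the $\sigma$-field generated by the edges with altitude in $(0,t]$.

**Lemma 5.1 (Mass of the bridges).** *Let $\theta=(p,s)\in\partial K$ with $s>0$, and take $u=p/\|p\|_\infty$. For every integer $n\ge1$,*

$$
\sum_{n\le h(z)<n+1}\mathbb Ew_\theta(0,z)\ge1. \tag{5.1}
$$

*Moreover, there are $c,C_0>0$ such that the set $V_N=\{x:\ 0<h(x)\le2N,\ |x|\le C_0N\}$ satisfies, for large $N$,*

$$
\sum_{x\in V_N}\mathbb Ew^+_\theta(0,x)\ge cN. \tag{5.2}
$$

*Proof.* Note that $p\neq0$, since $(0,s)$ is interior. For $n\le h(z)<n+1$, let $f_n(z)$ be the expected largest value of a path from $0$ to $z$ whose other vertices have height less than $n$. Put $U_n=\sum_zf_n(z)$. We claim that $U_n\ge1$, which implies (5.1).

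Suppose that $U_n<1$, and let $h(y)>0$. Cut a geodesic from $0$ to $y$ each time its height has increased by at least $n$ since the previous cut. This produces $k>h(y)/(n+1)-1$ complete pieces and a remainder. By Lemma 2.2, with (2.3) for the remainder,

$$
\mathbb Ew_\theta(0,y)\le\sum_{k>h(y)/(n+1)-1}U_n^k\le Ce^{-ch(y)}.
$$

Therefore $((1+\varepsilon)p,s)\in K$ for some $\varepsilon>0$. Since $(0,s)$ is interior, so is $\theta$, a contradiction.

Next, cut a path counted in $f_n(z)$ at its last vertex $z'$ of minimal height. Then $h(z')\le0$, and the second part is a bridge. Lemma 2.2 and (2.3) give

$$
f_n(z)\le\sum_{z'}e^{-\lambda_s(z')}\,\mathbb Ew^+_\theta(z',z).
$$

Put $Z(H)=\sum_{0<h(x)\le H}\mathbb Ew_\theta^+(0,x)$. Summing over $z$ and over $n\le N$, we get

$$
N\le\sum_{z'}e^{-\lambda_s(z')}\,Z(N+1+|z'|). \tag{5.3}
$$

By (2.2) and (2.3), $\mathbb Ew_\theta(0,x)\le\min\big(1,e^{\|p\|_\infty h(x)-c(s\wedge1)|x|}\big)$. Hence

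$$
\sum_{h(x)\le H}\mathbb Ew_\theta(0,x)\le CH^d\qquad(H\ge1). \tag{5.4}
$$

So the terms of (5.3) with $|z'|\ge N$ contribute $o(1)$, and the others contribute at most $CZ(2N)$. For $C_0$ large, the points with $|x|>C_0N$ contribute $o(1)$ to $Z(2N)$. This gives (5.2). ∎

**Remark 5.2.** Suppose that $s\le1$, that $\|p\|_\infty\le C_1s$, and that $N\ge s^{-2}$. Then $\sum_{z'}e^{-\lambda_s(z')}\le Cs^{-d}$, and (5.4) holds for $H\ge1/s$ with a constant independent of $s$. The two discarded contributions are $O(e^{-c\sqrt N})$. Hence (5.2) holds for $N\geq N_0$ with right-hand side $cs^dN$, where $c$, $C_0$ and $N_0$ do not depend on $s$.

In the next two lemmas, $u$ is arbitrary.

**Lemma 5.3 (Stopping inequality).** *Let $\theta\in K$, and let $A$ be a finite set of points of positive height. If the events $E_y\in\mathcal F_{h(y)}$, $y\in A$, are pairwise disjoint, then*

$$
\sum_{y\in A}\mathbb E\big[w_\theta^+(0,y);E_y\big]\le1 .
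$$

*Proof.* Call this sum $m$. Given $y_1,\dots,y_k\in A$, put $S_j=y_1+\dots+y_j$, and let $E(y_1,\dots,y_k)$ be the intersection over $j$ of the events $E_{y_j}$ translated by $S_{j-1}$. Distinct sequences give disjoint events. The $j$-th translated event and $w^+_\theta(S_{j-1},S_j)$ depend only on the edges with altitude in $(h(S_{j-1}),h(S_j)]$. By independence,

$$
m^k=\sum_{y_1,\dots,y_k}\mathbb E\Big[\prod_{j=1}^kw^+_\theta(S_{j-1},S_j);\,E(y_1,\dots,y_k)\Big]\le\sum_{y\in A+\dots+A}\mathbb Ew_\theta(0,y)\le Ck^d .
$$

Letting $k\to\infty$ gives $m\le1$. ∎

**Lemma 5.4 (Independent attempts).** *Let $\theta\in K$, let $V$ be a finite set of points of positive height, and let $G_x\in\mathcal F_{h(x)}$ for $x\in V$. Let $F$ be a set of edges with altitudes in $(0,h(\xi)]$, whose translates by the vectors of $M\mathbb Z^d$ are pairwise disjoint. Let the event $\mathcal E$ and the variable $W\ge0$ depend only on the weights in $F$, with $W\le w_\theta^+(0,\xi)$ on $\mathcal E$. Write $\mathcal E_x$ for the translate of $\mathcal E$ by $x$, and put $\mathcal S=\bigcup_{x\in V}(G_x\cap\mathcal E_x)$. Then*

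$$
\mathbb E[W;\mathcal E]\ \sum_{x\in V}\mathbb E\big[w^+_\theta(0,x);\,G_x\setminus\mathcal S\big]\le M^d .
$$

*Proof.* Let $V'$ be the intersection of $V$ with a coset of $M\mathbb Z^d$, listed in order of non-decreasing height. For $x\in V'$, let $O_x$ be the event that $G_{x'}\cap\mathcal E_{x'}$ fails for every $x'\in V'$ listed before $x$.

The events $G_x\cap\mathcal E_x\cap O_x$ are pairwise disjoint and belong to $\mathcal F_{h(x+\xi)}$. The weights in $F+x$ are independent of $(w_\theta^+(0,x),G_x,O_x)$. Indeed, this triple depends only on edges of altitude at most $h(x)$ and on the sets $F+x'$ with $x'\neq x$. So Lemma 5.3, applied to $A=V'+\xi$, gives

$$
\mathbb E[W;\mathcal E]\sum_{x\in V'}\mathbb E\big[w^+_\theta(0,x);G_x\cap O_x\big]\le1 .
$$

Since $O_x\supset\mathcal S^c$, it remains to sum over the $M^d$ cosets. ∎

## 6 Proof of Theorem 3.1

The theorem will follow from the next statement.

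**Proposition 6.1.** *There are no $\theta_*=(p_*,s_*)$, $\zeta=(q,\sigma)$ and $\beta>0$, with $0\le\sigma<s_*$, such that*

* *(a) $\theta_*-\alpha\zeta\in\partial K$ for $0\le\alpha\le1$;*
* *(b) $\theta_*+\alpha\zeta\notin K$ for $\alpha>0$;*
* *(c) $\frac12\theta_*+\beta\zeta\in K$.*

### 6.1 Preliminary estimates

In this subsection we suppose that such $\theta_*,\zeta,\beta$ exist. By (2.2), there is $c_0>0$ with $\lambda_{s'}(y)\ge c_0|y|$ for all $s'\ge s_*-\sigma$. Fix $\eta>0$ such that

$$
\eta\le\frac1{8d},\qquad\eta\le\frac\beta{16},\qquad2\eta\|q\|_\infty\le c_0,
$$

and put

$$
\theta=(p,s)=\theta_*-\eta\zeta,\qquad\rho=\frac\eta{2\beta},\qquad\theta^\flat=\rho\theta+\eta\zeta .
$$

By (a), $\theta\in\partial K$. Heights, bridges and the set $V_N$ are those of Lemma 5.1 for this $\theta$. Since $0\in K$, condition (c) gives $\rho\theta_*+\eta\zeta\in K$, and we also have $\rho\theta_*\in K$. Therefore $\theta^\flat=\rho\theta_*+(1-\rho)\eta\zeta$ belongs to $K$.

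The *score* of a path is $\ell(\pi)=\log w_\zeta(\pi)$. For fixed endpoints, it is non-increasing in $T(\pi)$. A *final segment* of a path is the part which follows one of its vertices, the whole path included. For large $N$, we set

$$
r=\frac{32d}\eta\log N,\qquad L=2d\log N .
$$

All constants below are independent of $N$.

**Lemma 6.2 (The bonus).** *For large $N$, there are a point $\xi$, a set $F$ of edges with diameter $O(\log N)$ and altitudes in $(0,h(\xi)]$, a random bridge $\pi^\sharp$ from $0$ to $\xi$ inside $F$, and an event $\mathcal E$, with the following properties.*

1. *Both $\pi^\sharp$ and $\mathcal E$ depend only on the weights in $F$.*
2. *On $\mathcal E$, we have $\ell(\pi^\sharp)\ge r/2$, and every final segment $\pi'$ of $\pi^\sharp$ has $w_\theta(\pi')\ge e^{-3\eta r}$.*
3. *$\mathbb E\big[w_{\theta_*}(\pi^\sharp);\mathcal E\big]\ge\frac12N^{-1/4}$.*

*Proof.* **Step 1: one block.** Put $\delta=\eta/(256d)$ and $\theta'=(p',s')=\theta_*+\delta\zeta$. By (b), some $y\in\mathbb Z^d$ satisfies $\mathbb Ew_{\theta'}(0,y)>1$. Then $p'\cdot y>c_0|y|$. Since $\|p'-p\|_\infty\le c_0$, it follows that $h(y)>0$. By monotone convergence, the expectation remains larger than $1$ when the paths are restricted to a suitable finite set of edges $F_1$.

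Let $j$ be an integer larger than $|h|$ at all vertices of $F_1$, and let $e$ be a signed coordinate vector with $h(e)=1$. Put $z=2je+ny$. Let $F_0$ be the union of

* the straight segment from $0$ to $je$,
* the sets $F_1+je+iy$ for $0\le i<n$,
* the straight segment from $je+ny$ to $z$.

All edges of $F_0$ have altitude in $(0,h(z)]$. Let $\pi^0$ be the fastest path from $0$ to $z$ in $F_0$. By Harris' inequality, $\mathbb Ew_{\theta'}(\pi^0)>1$ for $n$ large. We fix such an $n$.

**Step 2: a change of measure.** The function $\varphi(\alpha)=\log\mathbb Ew_{\theta_*+\alpha\zeta}(\pi^0)$ is convex and analytic on $(-1,\infty)$. We have $\varphi\le0$ on $(-1,0]$ by (a), and $\varphi(\delta)>0$. So $\varphi$ has a zero $\delta'\in[0,\delta)$.

We claim that $m:=\varphi'(\delta')$ is positive. Otherwise, convexity gives $\varphi\ge0$ on $(-1,\delta']$. Then $\varphi$ vanishes on $(-1,0]$, hence everywhere, which is false.

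Put $\tilde\theta=\theta_*+\delta'\zeta$. Under the probability measure with density $w_{\tilde\theta}(\pi^0)$, the time $T(\pi^0)$ is integrable and $\ell(\pi^0)$ has mean $m$. The mean of $\log w_{\tilde\theta}(\pi^0)$ is a relative entropy, so it is non-negative. Consequently, the mean of

$$
\log w_\theta(\pi^0)=\log w_{\tilde\theta}(\pi^0)-(\eta+\delta')\,\ell(\pi^0)
$$

is at least $-2\eta m$.

**Step 3: concatenation.** Let $k=\lceil r/m\rceil$ and $\xi=kz$. Let $F$ be the union of the disjoint blocks $F_0+iz$, $0\le i<k$, and let $\pi^\sharp$ be the concatenation of the fastest paths across these blocks. Let $\mathcal E$ be the event that $r/2\le\ell(\pi^\sharp)\le2r$ and that all final segments of $\pi^\sharp$ have $w_\theta\ge e^{-3\eta r}$.

Under the probability measure $\tilde{\mathbb P}$ with density $w_{\tilde\theta}(\pi^\sharp)$, the blocks are i.i.d. By the law of large numbers, the following statements hold with $\tilde{\mathbb P}$-probability tending to one:

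* $\ell(\pi^\sharp)=km+o(k)$;
* for all $i\le k$, the sum of $\log w_\theta$ over the last $i$ blocks is at least $-2\eta mi-o(k)$;
* every block is crossed in time $o(k)$, so that any part of a crossing has $\log w_\theta\ge-o(k)$.

Thus $\tilde{\mathbb P}(\mathcal E)\ge1/2$ for large $N$. Finally,

$$
\mathbb E\big[w_{\theta_*}(\pi^\sharp);\mathcal E\big]=\tilde{\mathbb E}\big[e^{-\delta'\ell(\pi^\sharp)};\mathcal E\big]\ge\tfrac12e^{-2\delta r}=\tfrac12N^{-1/4}.\qquad\blacksquare
$$

For $x\in V_N$, let $G_x\in\mathcal F_{h(x)}$ be the event that $\pi_x$ exists, that $\ell(\pi_x)\ge-L$, and that every final segment of $\pi_x$ has $w_\theta\ge e^{-L}$.

**Lemma 6.3 (Most bridges are good).** *For $x\in V_N$, we have $\mathbb E[w_\theta^+(0,x);G_x^c]\le CN^{-d}$.*

*Proof.* By (a), $\theta-\zeta/2\in K$. Hence

$$
\mathbb E\big[w_\theta(\pi_x);\ell(\pi_x)<-L\big]\le e^{-L/2}\,\mathbb Ew_{\theta-\zeta/2}(0,x)\le N^{-d}.
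$$

If a final segment starting at $z$ has value less than $e^{-L}$, then $h(z)\le2N$ and $w_\theta(\pi_x)\le e^{-L}w_\theta(0,z)$. By (5.4), this case contributes at most $CN^de^{-L}=CN^{-d}$. ∎

We call a path $\pi$ *promising* if $\ell(\pi)\ge r/4$ and every final segment of $\pi$ has $w_\theta\ge e^{-4\eta r}$.

**Lemma 6.4 (Promising paths are rare).** *For $x\in V_N$ and $y\in\mathbb Z^d$,*

$$
\mathbb E\big[w_\theta(0,x);\ \text{there is a promising path from }0\text{ to }y\big]\le CN^{-3d}.
$$

*Proof.* Let $\gamma$ be a geodesic from $0$ to $x$, and let $\pi$ be a promising path from $0$ to $y$. Let $z$ be the last vertex of $\pi$ which lies on $\gamma$. This vertex cuts $\gamma$ into two parts $\gamma_1,\gamma_2$. Let $\pi'$ be the final segment of $\pi$ after its last visit to $z$. The paths $\gamma_1,\gamma_2,\pi'$ are edge-disjoint.

The path $\gamma_1$ is at least as fast as the part of $\pi$ which precedes $\pi'$. Since $\sigma\ge0$, we get $\ell(\gamma_1)+\ell(\pi')\ge r/4$. We also have $w_\theta(\pi')e^{4\eta r}\ge1$. Using $\rho\le1/32$, we obtain

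$$
\begin{aligned}
w_\theta(0,x)&\le w_\theta(\gamma_1)\,w_\theta(\gamma_2)\;e^{\eta(\ell(\gamma_1)+\ell(\pi')-r/4)}\,\big(w_\theta(\pi')e^{4\eta r}\big)^\rho\\
&\le e^{-\eta r/8}\;w_{\theta_*}(\gamma_1)\,w_\theta(\gamma_2)\,w_{\theta^\flat}(\pi').
\end{aligned}
$$

Now $e^{-\eta r/8}=N^{-4d}$ and $\theta^\flat\in K$. By Lemma 2.2, the expectation in the statement is therefore at most

$$
N^{-4d}\sum_z\mathbb Ew_{\theta_*}(0,z)\;\mathbb Ew_\theta(z,x).
$$

Each term of the sum is at most $1$. It is also at most $e^{p\cdot x+\eta q\cdot z-c_0|z|}\le e^{CN-c_0|z|/2}$. So the sum is $O(N^d)$. ∎

### 6.2 End of the proof

*Proof of Proposition 6.1.* We apply Lemma 5.4 to the tilt $\theta_*\in K$, the set $V_N$, the events $G_x$, and the bonus of Lemma 6.2. We take $W=w_{\theta_*}(\pi^\sharp)$ and $M=O(\log N)$.

On $G_{x'}\cap\mathcal E_{x'}$, the bridge $\pi_{x'}$ followed by the translated bonus is promising, because $L\le r/4$ and $L\le\eta r$. So $\mathcal S$ implies the existence of a promising path from $0$ to a point of $V_N+\xi$. Since $|V_N|\le CN^d$, Lemma 6.4 gives

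$$
\sum_{x\in V_N}\mathbb E\big[w^+_\theta(0,x);\mathcal S\big]\le CN^{-d}.
$$

Together with (5.2) and Lemma 6.3, this yields

$$
\sum_{x\in V_N}\mathbb E\big[w_\theta^+(0,x);G_x\setminus\mathcal S\big]\ge cN-C .
$$

On $G_x$, we have $w^+_{\theta_*}(0,x)=w_\theta^+(0,x)e^{\eta\ell(\pi_x)}\ge N^{-1/4}w_\theta^+(0,x)$. Lemma 5.4 thus gives

$$
\tfrac12N^{-1/2}(cN-C)\le C(\log N)^d,
$$

which is false for large $N$. ∎

We record one consequence.

**Lemma 6.5 (Rays).** *Let $\theta\in K\setminus\{0\}$. If $\theta/2\in\partial K$, then the whole ray $\{\alpha\theta:\alpha\ge0\}$ lies in $K$.*

*Proof.* No point of the ray is interior to $K$, since otherwise $\theta/2$ would be interior. Suppose that the intersection of the ray with $K$ has a last point $\theta_*$. Then $\theta_*$, $\zeta=\theta_*/2$ and $\beta=1$ satisfy (a), (b) and (c), which contradicts Proposition 6.1. ∎

*Proof of Theorem 3.1.* Let $(x,t)\in\mathcal C$, and suppose that (2.4) has two distinct maximisers. The form $p\cdot x-st$ is constant on the line through them. So this line meets $K$ in a compact segment of maximisers, which lies in $\partial K$.

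Orient the line by a vector $\zeta=(q,\sigma)$ with $\sigma\ge0$, and let $\theta_*=(p_*,s_*)$ be the last point of the segment. Then $s_*>0$, because $K$ has only one point with $s=0$. After shortening $\zeta$, we have $\sigma<s_*$, and (a) and (b) hold.

For small $\varepsilon>0$, we have $J(x,t-\varepsilon)<\infty$, whereas

$$
p_*\cdot x-s_*(t-\varepsilon)=J(x,t)+s_*\varepsilon>0 .
$$

Hence the ray through $\theta_*$ is not contained in $K$. By Lemma 6.5, $\theta_*/2$ is interior to $K$, so that (c) holds for some $\beta>0$. This contradicts Proposition 6.1.

The maximiser is therefore unique, and $J$ is continuously differentiable on $\mathcal C$. The last assertion follows because $J(x,t)=0$ for $t>\mu(x)$. ∎

*Proof of Corollary 3.2.* By (2.4) and Theorem 3.1,

$$
\lambda_s(x)\le s(\mu(x)-\varepsilon)+J(x,\mu(x)-\varepsilon)<s\mu(x)
$$

for small $\varepsilon$. This is the first assertion.

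For the second, note that $\lambda_s$ is the support function of the compact slice $\{p:(p,s)\in K\}$. If it is not differentiable at some $x\ne0$, the boundary of this slice contains a segment. This provides $\theta_*=(p_*,s)$ and $\zeta=(q,0)$ satisfying (a) and (b).

By Proposition 6.1, $\theta_*/2$ is not interior. By Lemma 6.5, the ray through $\theta_*$ lies in $K$, and the upper bound in (2.2) then forces $\|p_*\|_\infty\le as$. On the other hand, the lower bound in (2.2) for the weights $\tau_e-a$ gives $\lambda_s(y)\ge(as+c)|y|$. So $\theta_*$ is interior, a contradiction. ∎

## 7 Proof of Theorem 3.3

We repeat the argument with explicit constants. Let $\mu=\mu(e_1)>a$ and $h(y)=y_1$. By symmetry and convexity, $\lambda_s(y)\ge\lambda_s(e_1)|y_1|$. Hence $\theta_s=(\lambda_s(e_1)e_1,s)$ lies in $\partial K$.

Put $D(s)=\mu s-\lambda_s(e_1)$. This function is convex, with $D(0)=0$, and $0<D(s)\le\mu s$ for $s>0$ by Corollary 3.2. In particular, it is increasing.

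The *gain* of a path from $x$ to $y$ is $g(\pi)=\mu(y_1-x_1)-T(\pi)$, and $g(0,y)$ denotes the gain of a geodesic. For a path from $0$ to $y$, we have $e^{sg(\pi)}=w_{\theta_s}(\pi)e^{D(s)y_1}$, so that

$$
\mathbb Ee^{sg(0,y)}\le e^{D(s)y_1}. \tag{7.1}
$$

We fix

$$
\eta=\frac1{16d},\qquad A=\frac{8d}\eta,\qquad\delta=\frac1{4A}.
$$

**Lemma 7.1.** *For all small $s_*>0$, we have $D(s_*)\ge D\big((1+\delta)s_*\big)^{20d}$.*

*Proof.* Suppose that the inequality fails at some small $s_*$. The constants below do not depend on $s_*$. Put

$$
s=(1-\eta)s_*,\qquad s'=(1+\delta)s_*,\qquad N=\Big\lfloor\frac1{D(s_*)}\Big\rfloor,\qquad r=\frac{A\log N}{s_*},
$$

$$
n=\Big\lceil\frac{(2A+d+1)\log N}{D(s')}\Big\rceil,\qquad R=C_2n,\qquad Q=[-R,R]^d\cap\mathbb Z^d,
$$

where $C_2$ is a large integer. We write $kQ$ for the box of radius $kR$. Our assumption implies that $N$ is large and that

$$
1/s\le CN^{1/(20d)},\qquad R\le CN^{1/(20d)}\log N. \tag{7.2}
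$$

**Step 1: the bonus.** By (5.1) applied to $\theta_{s'}$,

$$
\sum_{z_1=n}\mathbb Ee^{s'g(0,z)}\ge e^{D(s')n}\ge N^{2A+d+1}.
$$

Cutting at the first exit from $Q$ and using Lemma 2.2 and (2.2), we see that the geodesics which leave $Q$ contribute at most $Ce^{s'\mu n}R^de^{-cs'R}s'^{-d}$ to this sum. Since $s'n\ge(\log N)/\mu$, this is at most $1$ when $C_2$ is large. So the largest gain $g^*$ of a path from $0$ inside $Q$ satisfies

$$
\mathbb Ee^{s'g^*}\ge N^{2A+1}. \tag{7.3}
$$

Let $P$ be the probability that some path from $0$ inside $2Q$ has gain at least $r$. One edge increases the gain by at most $\mu$. Hence a self-avoiding path with gain at least $k(r+\mu)$ contains $k$ disjoint pieces with gain at least $r$. By (2.5),

$$
\mathbb P\big(g^*\ge k(r+\mu)\big)\le(|Q|P)^k .
$$

If $|Q|P\le\frac12e^{-s'(r+\mu)}$, this gives $\mathbb Ee^{s'g^*}\le2e^{s'(r+\mu)}\le CN^{2A}$, contrary to (7.3). Therefore $P\ge cR^{-d}e^{-s'r}$.

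A path with gain at least $r$ contains a bridge with gain at least $r$. Indeed, stop it at its first vertex of maximal height, and start it at the last lowest vertex before that one. We take a union bound over the two endpoints. It follows that, for some $\xi\in4Q$, the event

$$
\mathcal E=\{\text{some bridge from }0\text{ to }\xi\text{ inside }4Q\text{ has gain at least }r\}
$$

satisfies

$$
e^{s_*r}\,\mathbb P(\mathcal E)\ge cR^{-3d}e^{-\delta s_*r}=cR^{-3d}N^{-1/4}. \tag{7.4}
$$

**Step 2: the attempts.** By (7.2) and Remark 5.2,

$$
\sum_{x\in V_N}\mathbb Ee^{sg(\pi_x)}\ge cs^dN .
$$

Let $L=(2d/s)\log N$, so that $L\le r/2$, and let $G_x=\{g(\pi_x)\ge-L\}$. By (7.1) and $ND(s_*)\le1$,

$$
\mathbb E\big[e^{sg(\pi_x)};G_x^c\big]\le e^{-sL/2}\,\mathbb Ee^{sg(0,x)/2}\le CN^{-d}.
$$

The event $\mathcal S$ of Lemma 5.4 implies that $g(0,y)\ge r/2$ for some $y\in V_N+\xi$. Such points have $y_1\le3N$, so (7.1) gives $\mathbb P(\mathcal S)\le CN^{d-A/2}$. By Hölder's inequality,

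$$
\mathbb E\big[e^{sg(\pi_x)};\mathcal S\big]\le\big(\mathbb Ee^{s_*g(0,x)}\big)^{1-\eta}\,\mathbb P(\mathcal S)^\eta\le CN^{-3d}.
$$

Moreover, on $G_x$,

$$
w^+_{\theta_{s_*}}(0,x)\ge e^{-2}e^{-\eta s_*L}e^{sg(\pi_x)}\ge e^{-2}N^{-1/4}e^{sg(\pi_x)} .
$$

We now apply Lemma 5.4 to $\theta_{s_*}$, with $W=e^{s_*r-1}$ and $M=9R$. With (7.4), we obtain

$$
cR^{-3d}N^{-1/2}\big(cs^dN-C\big)\le(9R)^d .
$$

By (7.2), this implies $N^{1/2}\le CN^{1/4}(\log N)^{4d}$, which is false when $s_*$ is small. ∎

*Proof of Theorem 3.3.* Put $c_d=\log(1+\delta)/\log(20d)$. Iterating Lemma 7.1 gives

$$
D(s)\ge\exp\big(-Cs^{-1/c_d}\big),\qquad0<s\le1 .
$$

By (2.4), $J(e_1,\mu-\varepsilon)=\sup_{s\ge0}(s\varepsilon-D(s))$, and only the values of $s$ with $D(s)<s\varepsilon$ matter. The ratio $D(s)/s$ is non-decreasing. So for $\varepsilon<D(1)$, these values satisfy $s\le1$, and hence $\exp(-Cs^{-1/c_d})\le\varepsilon$. Thus $s\le C(\log(1/\varepsilon))^{-c_d}$, and the theorem follows. ∎
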